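\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\en}{\mathfrak{h}}
\newcommand{\hE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}

\title{Coarsening and phase selection for a class of semilinear parabolic
equations with random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theory of phase ordering makes two basic predictions for the Allen--Cahn
equation started from a disordered state: the domains of the two phases grow
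without bound, and any initial excess of one phase makes the other disappear.
In this paper we prove both predictions on $\R^d$, in every dimension, for a
class of double-well potentials that includes the quartic and the
Flory--Huggins potentials. We first use the stabilized integral form behind
the maximum bound principle to obtain two-sided pointwise bounds on the
difference of two ordered solutions. We then show that the logarithm of this
difference, averaged against the energy density, must grow unless the energy
is small. For independent, identically distributed and nonconstant cell
values, this bounds the energy per unit volume by $C/\log t$. Combining this
bound with an inequality of Talagrand, we prove that an arbitrarily small bias
drives the solution in mean to the majority phase. We also show that the
energy bound is optimal in one dimension, up to a power of $\log\log t$.
\end{abstract}

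\section{Introduction}

Consider a semilinear parabolic equation
\begin{equation}\label{model}
u_t=\Delta u+f(u),\qquad f=-F',\qquad t>0,\ x\in\R^d,
\end{equation}
where $F$ is a double-well potential with minima at $\pm1$. Such equations
describe a material that has been cooled suddenly through an order-disorder
transition. The best known one is the Allen--Cahn equation \cite{AlCa79}, with
$F(u)=\frac14(1-u^2)^2$. The disordered state just after the quench is modeled
by initial data whose values in different cells are independent.

The physical theory of this situation \cite{Bray94,OhJaKa82} contains two basic
predictions. The first is \emph{coarsening}: space divides into domains where
$u$ is close to $1$ or to $-1$, and these grow without bound, so that the
energy per unit volume $\hE(t)$ tends to zero. The expected rate for symmetric
data is $t^{-1/2}$ when $d\ge2$ and $1/\log t$ when $d=1$. The second is
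\emph{phase selection}: if one phase is initially favored, however slightly,
then the other one disappears.

Coarsening cannot hold for all data, because \eqref{model} has many periodic
equilibria of positive energy density. This obstruction explains why the
method of Kohn and Otto \cite{KoOt02} for phase separation models shows only
that coarsening is not too fast. Energy flux arguments show that solutions
spend most of their time near equilibria \cite{GaSl01}, but they do not
distinguish $\pm1$ from the unstable ones. On a bounded convex domain with the
Neumann boundary condition, stable equilibria are constant
\cite{CaHo78,Matano79} and generic solutions approach the set of equilibria
\cite{Hirsch88}, but these results give no estimate that survives the limit of
infinite volume. In one dimension the slow motion and annihilation of
transition layers are well understood \cite{CaPe89,Chen04,FuHa89}, and
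Eckmann and Rougemont \cite{EcRo98} studied coarsening on the line for
suitably prepared data.

For random data in higher dimensions, the closest work we know is that of
Hairer, L\^e, and Rosati \cite{HaLeRo23}. In a scaling limit of Gaussian data,
they showed that interfaces form along the nodal set of a Gaussian field and
then move by mean curvature. A critical scaling in the plane is treated in
\cite{GaRoZy25}. These results concern windows of time tied to a small
parameter, and not the limit $t\to\infty$ for a fixed initial law. For the
zero-temperature stochastic Ising model, which is a lattice relative of
\eqref{model}, phase selection was proved for a large bias in \cite{FoScSi02},
and for a fixed bias in sufficiently high dimension in \cite{Morris11}. The
latter paper records the conjecture that any bias suffices for that model when
$d\ge2$. To our knowledge, neither prediction has been proved for
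\eqref{model} with independent data.

In this paper we answer the following question: \emph{Does the solution of
\eqref{model} with independent initial values coarsen, and does every bias
select a phase?} Our starting point is the idea on which Du, Ju, Li, and Qiao
\cite{DuJuLiQi21} built their theory of the maximum bound principle (MBP).
After a stabilizing term $\kappa u$ is added to both sides of the equation,
the nonlinearity becomes nondecreasing, and the variation-of-constants formula
becomes a convex combination. In \cite{DuJuLiQi21} this structure is used to
design exponential time differencing schemes; it is related to the monotone
iteration of \cite{Sattinger72}, and order properties of the flow and of its
discretizations are also studied in \cite{LiWa26}. Here we apply it to pairs
of solutions. It shows that the solution is a monotone and nearly local
function of the random cell values, and it bounds from below the response to
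raising some of them.

We obtain three results. First, for every nonconstant law of the cell values
and every $d\ge1$,
\[
\hE(t)\le \frac{C}{\log t}\qquad\text{(Theorem \ref{thm_coarsen})}.
\]
Second, if the cell values are biased by an amount $h\in(0,\frac14]$, for
example if they equal $\pm1$ with probabilities $\frac12\pm h$, then
\[
\E\int_{[0,1)^d}|u(t,x)-1|\,\d x\le C(\log t)^{-ch}
\qquad\text{(Theorem \ref{thm_select})}.
\]
Third, for symmetric data in one dimension the first bound cannot be improved
by a factor $(\log\log t)^{-a}$ with $a>1$ (Theorem \ref{thm_sharp}). No
smallness of the data or of the cells is assumed. We do not obtain the
conjectured rate $t^{-1/2}$ for $d\ge2$.

The main new ingredient is an inequality for the logarithm of the difference
of two ordered solutions, weighted by the energy density. It is a dynamical
counterpart of two devices from stability theory, namely taking the logarithm
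of a positive solution of the linearized equation \cite{FiSc80} and using
$|\nabla u|$ as a test function \cite{StZu98}. The growth that it detects is
measured by the discrepancy function of Modica \cite{Modica85}, whose parabolic
theory is due to Ilmanen \cite{Ilmanen93} and Soner \cite{Soner97}. For phase
selection we use the theory of influences and sharp thresholds
\cite{BKKKL92,FrKa96,Talagrand94}. The use of approximate translation
invariance to make all influences small is in the spirit of \cite{BeKaSc03}.

The paper proceeds as follows. Section \ref{sect_frame} contains the
assumptions, the consequences of stabilization, and examples. Coarsening is
proved in Section \ref{sect_coarsen} and phase selection in Section
\ref{sect_select}. Section \ref{sect_sharp} treats the optimality of the rate
in one dimension, and Section \ref{sect_conclusion} lists some remaining
questions.

\section{Stabilized form of the model equation}
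\label{sect_frame}

\subsection{Basic framework}

We impose the following conditions on the potential and on the data.

\begin{assumption}[Requirements on $F$]\label{assump_F}
The function $F\in C^\infty([-1,1])$ is even, $F(1)=F'(1)=0$, and $F'''>0$ on
$(0,1]$.
\end{assumption}

\begin{assumption}[Requirements on $u_0$]\label{assump_data}
The initial value is
\[
u_0(x)=\sum_{z\in\Z^d}\xi_z\,\phi(x-z),
\]
where

{\rm(a)} $\phi\ge0$ is measurable and compactly supported, $\int\phi>0$, and
$\sum_z\phi(x-z)\le1$;

{\rm(b)} the $\xi_z$ are independent and identically distributed in $[-1,1]$,
and there is $\gamma\in(0,1]$ such that
$\Pb(\xi_z\ge\xi_{z'}+\gamma)\ge\gamma$ for $z\ne z'$.
\end{assumption}

A number $\gamma$ as in (b) exists exactly when the law of $\xi_z$ is not a
point mass. The letters $c$ and $C$ denote positive constants that depend only
on $d$, $F$, $\phi$, and $\gamma$, and may change from line to line.

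\begin{lemma}\label{lem_psi}
Under Assumption \ref{assump_F}, the function $\psi=\sqrt{2F}$ is smooth on
$[-1,1]$, and
\[
c(1-|s|)\le\psi(s)\le C(1-|s|),\qquad c\le-\psi''(s)\le C .
\]
Moreover, $f(s)\ge c(1-s)$ for $s\in[\frac12,1]$.
\end{lemma}

\begin{proof}
The function $F'$ is strictly convex on $[0,1]$ and vanishes at both ends.
Hence $F'<0$ on $(0,1)$ and $F''(1)>0$. This gives the bound on $f$. It also
shows that $F$ is $(1-s^2)^2$ times a smooth positive function, which gives
the smoothness of $\psi$ and the first pair of inequalities. Finally, for
$s\in[0,1]$,
\[
-\psi^3\psi''=(F')^2-2FF''=2\int_s^1F(y)F'''(y)\,\d y\ge c(1-s)^3 ,
\]
and $\psi$ is even.
\end{proof}

As in \cite{DuJuLiQi21}, we fix $\kappa=\max_{[-1,1]}|f'|$ and put
$N(s)=\kappa s+f(s)$. Then
\begin{equation}\label{N}
0\le N'\le2\kappa\quad\text{on }[-1,1],\qquad N(\pm1)=\pm\kappa .
\end{equation}
With $S(t)=\e^{t\Delta}$, the equation \eqref{model} takes the form
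\begin{equation}\label{duhamel}
u(t)=\e^{-\kappa t}S(t)u_0
+\int_0^t\kappa\e^{-\kappa(t-s)}S(t-s)\frac{N(u(s))}{\kappa}\,\d s .
\end{equation}
The scalar weights in \eqref{duhamel} are positive and add up to one. Part (i)
of the next lemma is the MBP, and the other parts are its pointwise versions
for two solutions.

\begin{lemma}\label{lem_stab}
Let $u_0,v_0:\R^d\to[-1,1]$ be measurable.

{\rm(i)} There are unique solutions $u$ and $v$ of \eqref{duhamel} with values
in $[-1,1]$ and these initial data.

{\rm(ii)} If $u_0\le v_0$, then $v(t)-u(t)\ge\e^{-\kappa t}S(t)(v_0-u_0)\ge0$.

{\rm(iii)} In general, $|v(t)-u(t)|\le\e^{\kappa t}S(t)|v_0-u_0|$. In
particular, if $u_0=v_0$ on $x+[-R,R]^d$, then
\begin{equation}\label{local}
|v(t,x)-u(t,x)|\le4d\,\exp\Big(\kappa t-\frac{R^2}{4t}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Iterate the right-hand side of \eqref{duhamel}, starting from zero. By
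\eqref{N}, each iterate is a convex combination of functions with values in
$[-1,1]$. Since $N$ is Lipschitz continuous, the iterates converge uniformly on
bounded time intervals, and the solution is unique.

If $u_0\le v_0$, the iterates are ordered because $N$ is nondecreasing. The
difference of the integral terms is then nonnegative, which gives (ii). The
first inequality in (iii) is inherited by each iterate from the previous one,
because
\[
\e^{-\kappa t}+2\kappa\int_0^t\e^{-\kappa(t-s)}\e^{\kappa s}\,\d s=\e^{\kappa t}.
\]
The Gaussian tail bound in each coordinate then gives \eqref{local}.
\end{proof}

From now on $u$ is the solution with the data of Assumption \ref{assump_data},
and $\psi,\psi',\psi''$ are evaluated at $u$ unless stated otherwise. By the
MBP and interior parabolic regularity, $u$ is smooth for $t>0$, and each of its
derivatives is bounded on $[1,\infty)\times\R^d$ by a constant that does not
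depend on the data. Comparison with the solutions $\pm1$ in Lemma
\ref{lem_stab}-(ii) shows that almost surely $|u|<1$ for $t>0$. A nonnegative
function $g$ on $\R^d$ whose Hessian has norm at most $M$ satisfies
$|\nabla g|^2\le2Mg$, as one sees by evaluating $g$ at $x-\nabla g(x)/M$.
Taking $g=1\pm u$, we find
\begin{equation}\label{glaeser}
|\nabla u|^2\le C\psi,\qquad t\ge1 .
\end{equation}

A random field is called \emph{stationary} if its law is invariant under the
translations of $\Z^d$. For such a field $A$ we write
\[
\av{A}=\E\int_YA(x)\,\d x,\qquad Y=[0,1)^d .
\]
If $B$ is a bounded stationary $C^1$ vector field, its expected fluxes through
opposite faces of $Y$ cancel, so that
\begin{equation}\label{div}
\av{\dv B}=0 .
\end{equation}
The \emph{energy density}, the \emph{discrepancy}, and the \emph{energy per
unit volume} are
\[
\en=\tfrac12|\nabla u|^2+F(u),\qquad
\zeta=|\nabla u|^2-\psi^2,\qquad
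\hE(t)=\av{\en(t)} .
\]
By the ergodic theorem, $\hE(t)$ is almost surely the limit of the averages of
$\en(t)$ over large cubes. From \eqref{model} we obtain
\begin{equation}\label{flux}
\en_t=\dv(u_t\nabla u)-u_t^2 .
\end{equation}
Thus $\hE'=-\av{u_t^2}$ for $t\ge1$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{dissip}
\int_1^T\av{|u_t|}\,\d t\le\sqrt{T\hE(1)}\le C\sqrt T .
\end{equation}

\subsection{Examples of the potential and of the initial data}

\begin{example}\rm
The quartic potential $F(s)=\frac14(1-s^2)^2$ satisfies Assumption
\ref{assump_F}, since $F'''(s)=6s$. The assumption is unchanged when $F$ is
multiplied by a positive number. By scaling, the ratio between the cell size
and the interface width is therefore arbitrary.
\end{example}

\begin{example}\rm
For $0<\theta<\theta_c$, the Flory--Huggins potential
\[
W(s)=\tfrac\theta2\big[(1+s)\ln(1+s)+(1-s)\ln(1-s)\big]-\tfrac{\theta_c}2s^2
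\]
has its minima at two points $\pm s_*$ with $0<s_*<1$, and
$W'''(s)=2\theta s(1-s^2)^{-2}$. If the order parameter is divided by $s_*$,
the potential becomes $F(s)=s_*^{-2}[W(s_*s)-W(s_*)]$, which satisfies
Assumption \ref{assump_F}.
\end{example}

\begin{example}\rm
If $\phi$ is the indicator function of $Y$, then $u_0$ is a random
checkerboard. If $\phi$ is the multilinear hat function, then $u_0$
interpolates independent nodal values, as is usual in computations.
\end{example}

\section{Coarsening for random initial data}
\label{sect_coarsen}

We compare $u$ with a second solution whose data are raised on a sparse random
set of cells. We shall see that the difference would grow exponentially if the
energy stayed large, whereas for probabilistic reasons it remains small.

\subsection{Growth of an ordered perturbation}

Put $\alpha=-\psi\psi''$, so that $c\psi\le\alpha\le C\psi$ by Lemma
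\ref{lem_psi}.

\begin{lemma}\label{lem_growth}
Let $v$ be a solution with values in $[-1,1]$ such that the pair $(u,v)$ is
stationary and $w=v-u>0$ for $t>0$. Then, for $1\le s<T$,
\begin{equation}\label{growth}
-\int_s^T\av{\alpha\zeta}\,\d t
\le C\Big\langle\log\frac3{w(s)}\Big\rangle+C\int_s^T\Av{w+|u_t|}\,\d t .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=(\nabla u,\psi)\in\R^{d+1}$, so that $\en=\frac12|\Phi|^2$. The
first $d$ components of $\Phi$ are annihilated by $\partial_t-\Delta-f'(u)$.
For the last one, the relations $f=-\psi\psi'$ and
$f'=-(\psi')^2-\psi\psi''$ give
\[
\big(\partial_t-\Delta-f'(u)\big)\psi
=\psi'f-\psi''|\nabla u|^2-f'\psi=-\psi''\zeta .
\]
Hence $\en_t=\Delta\en-|\nabla\Phi|^2+2f'(u)\en+\alpha\zeta$. Averaging and
using $\hE'=-\av{u_t^2}$, we get
\begin{equation}\label{unstable}
\Av{f'(u)\en-\tfrac12|\nabla\Phi|^2}=-\tfrac12\av{\alpha\zeta}-\tfrac12\av{u_t^2}.
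\end{equation}

The difference $w$ solves $w_t=\Delta w+aw$, where
$a=\int_0^1f'(u+yw)\,\d y$ satisfies $|a-f'(u)|\le Cw$. For $0<\varepsilon\le1$
define $\ell=\log\frac{w+\varepsilon}3$. Then $\ell\le0$, the function $\ell$
and its derivatives are bounded for $t\ge1$, and
\[
\ell_t=\Delta\ell+|\nabla\ell|^2+a_\varepsilon,\qquad
a_\varepsilon=\frac{aw}{w+\varepsilon}.
\]
By \eqref{flux} and \eqref{div},
\[
\frac{\d}{\d t}\av{\en\ell}
=\Av{\en|\nabla\ell|^2-(\nabla\en+u_t\nabla u)\cdot\nabla\ell+a_\varepsilon\en}
-\av{u_t^2\ell}.
\]
The contribution $-\av{u_t^2\ell}$ is nonnegative. Since
$|\nabla\en+u_t\nabla u|\le|\Phi|(|\nabla\Phi|+|u_t|)$, completing the square
in $|\Phi||\nabla\ell|$ gives
\[
\frac{\d}{\d t}\av{\en\ell}
\ge\Av{a_\varepsilon\en-\tfrac12(|\nabla\Phi|+|u_t|)^2}.
\]
We insert \eqref{unstable} and use the bounds on $|\nabla\Phi|$ and $|u_t|$ to
obtain
\[
\frac{\d}{\d t}\av{\en\ell}
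\ge-\tfrac12\av{\alpha\zeta}-C\av{|u_t|}-C\Av{|a_\varepsilon-f'(u)|}.
\]
Now integrate over $[s,T]$. At time $T$ we have $\av{\en\ell}\le0$, and at
time $s$ we have $-\av{\en\ell}\le C\av{\log(3/w(s))}$. Since $w>0$, the
functions $a_\varepsilon$ converge boundedly to $a$ as $\varepsilon\to0$, and
\eqref{growth} follows.
\end{proof}

\begin{remark}\rm
For an equilibrium, Modica's inequality \cite{Modica85} says that $\zeta\le0$.
Then \eqref{unstable} shows that $\sqrt{\en}$ is an unstable direction unless
$\zeta$ vanishes. The weight $\en$ is needed in the time-dependent argument.
It ignores the interior of the domains, where $w$ decays exponentially, and by
\eqref{flux} its source term has the favorable sign.
\end{remark}

\subsection{Estimates for the discrepancy}

Let
\[
r=\int_0^u\frac{\d s}{\psi(s)},\qquad
q=|\nabla r|^2=\frac{|\nabla u|^2}{\psi^2},
\]
so that $\zeta=\psi^2(q-1)$. The next lemma replaces Modica's inequality for
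our data. We write $\zeta^+=\max\{\zeta,0\}$.

\begin{lemma}\label{lem_modica}
For every $T\ge1$, it holds that
$\int_1^T\av{\alpha\zeta^+}\,\d t\le C\sqrt T$.
\end{lemma}

\begin{proof}
In terms of $r$, the equation \eqref{model} reads $r_t=\Delta r+\psi'(q-1)$.
Differentiating it and using $\nabla\psi=\psi'\psi\nabla r$ and
$\nabla\psi'=\psi''\psi\nabla r$, we find
\[
q_t=\Delta q-2|\nabla^2r|^2+2\psi'\nabla r\cdot\nabla q-2\alpha q(q-1).
\]
After multiplication by $\psi^2$ this yields
\[
\psi^2q_t\le\dv(\psi^2\nabla q)-2\alpha q\zeta .
\]
Let $g$ be smooth and convex, with $g=0$ on $(-\infty,1]$ and $0\le g'\le1$.
Since $q\zeta\ge\zeta^+$ wherever $g'(q)>0$, we have
\begin{equation}\label{gq}
\big(\psi^2g(q)\big)_t
\le2\psi\psi'u_t\,g(q)+\dv\big(g'(q)\psi^2\nabla q\big)-2\alpha g'(q)\zeta^+ .
\end{equation}
By \eqref{glaeser}, $\psi g(q)\le\psi q\le C$. For the same reason the vector
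field
\[
\psi^2\nabla q=\nabla|\nabla u|^2-2\psi'\frac{|\nabla u|^2}{\psi}\nabla u
\]
is bounded for $t\ge1$. We integrate \eqref{gq} over $[1,T]\times Y$ and take
expectations. By \eqref{div} and \eqref{dissip},
\[
2\int_1^T\av{\alpha g'(q)\zeta^+}\,\d t\le C+C\int_1^T\av{|u_t|}\,\d t\le C\sqrt T .
\]
It remains to let $g'$ increase to the indicator function of $(1,\infty)$.
\end{proof}

We next show that a small discrepancy and a small time derivative force a
small energy. Define
\[
D(t)=\Av{\psi|\zeta|+|u_t|}.
\]

\begin{lemma}\label{lem_energy}
There is a constant $C_0>0$ such that, for all $t\ge1$ and $L\ge1$,
\[
\hE(t)\le\frac CL+C\e^{C_0L}D(t)+C\sqrt{D(t)} .
\]
\end{lemma}

\begin{proof}
Let $\Psi(u)=\int_0^u\psi(s)\,\d s$. Let $\chi:\R\to[0,1]$ be smooth, equal to
$1$ on $[-1,1]$ and supported in $[-2,2]$. Regarding $r$ as a function of $u$,
set
\[
\omega(u)=\frac{\Psi(u)\chi(r/L)}{\psi(u)} .
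\]
Since $|\d\log\psi/\d r|=|\psi'|\le C$, we have $\psi\ge c\e^{-CL}$ on the
support of $\omega$. Hence, for a suitable $C_0$,
\[
|\omega|\le C\e^{C_0L},\qquad|\omega'|\le C\e^{C_0L}\psi .
\]
Using $\Delta u=u_t+\psi\psi'$ and $|\nabla u|^2=\psi^2+\zeta$, we compute
\begin{align*}
\dv(\omega\nabla u)&=\psi\,(\omega\psi)'+\omega'\zeta+\omega u_t\\
&=\psi^2\chi(r/L)+L^{-1}\Psi\chi'(r/L)+\omega'\zeta+\omega u_t .
\end{align*}
It follows from \eqref{div} that
$\av{\psi^2\chi(r/L)}\le C/L+C\e^{C_0L}D$.

The function $\psi$ decreases with $|r|$, and $\d\Psi/\d r=\psi^2$. Thus
$\psi^2|r|\le|\Psi|\le C$, which gives $\psi^2(1-\chi(r/L))\le C/L$. Finally,
$|\zeta|\le C\psi$ by \eqref{glaeser}, so that
$\av{|\zeta|}\le\av{\zeta^2}^{1/2}\le C\sqrt D$. The identity
$\hE=\av{\psi^2}+\frac12\av\zeta$ completes the proof.
\end{proof}

\subsection{Decay of the energy}

The randomness of the data is used in the following construction. The raised
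cells must be rare enough to be statistically invisible up to time $T$, and
frequent enough to be felt everywhere much earlier.

\begin{lemma}\label{lem_sprinkle}
Let $T\ge16$ and $s=T^{3/4}$. There is a solution $v$ as in Lemma
\ref{lem_growth} such that
\[
\sup_{1\le t\le T}\av{w(t)}\le CT^{-1/4},\qquad
\Big\langle\log\frac3{w(s)}\Big\rangle\le CT^{3/4}.
\]
\end{lemma}

\begin{proof}
Put $\delta=T^{-3d/4}$, and let $(\tilde\xi_z)$ be an independent copy of
$(\xi_z)$. Independently for each $z$, set $\xi_z'=\max\{\xi_z,\tilde\xi_z\}$
with probability $\delta$, and $\xi_z'=\xi_z$ otherwise. Let $v$ be the
solution with the cell values $\xi_z'$. The pair $(u,v)$ is stationary, and
$v\ge u$ by Lemma \ref{lem_stab}-(ii).

Let $\mu$ be the law of $\xi_z$. The law of $\max\{\xi_z,\tilde\xi_z\}$ is at
most $2\mu$, so the law of $\xi_z'$ has a density $p$ with respect to $\mu$
satisfying $|p-1|\le\delta$. Apply \eqref{local} with $R=2\sqrt{\kappa+1}\,T$.
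It gives a set $\Lambda\subset\Z^d$ with $|\Lambda|\le CT^d$ such that setting
the cell values outside $\Lambda$ to zero changes the solution on
$(0,T]\times Y$ by at most $C\e^{-T}$. Thus $\int_Yu(t)$ and $\int_Yv(t)$ are,
up to this error, the same function of $(\xi_z)_{z\in\Lambda}$ and of
$(\xi_z')_{z\in\Lambda}$, and this function is bounded by $1$. Therefore
\begin{align*}
\av{w(t)}=\av{v(t)}-\av{u(t)}
&\le C\e^{-T}+\E\Big|\prod_{z\in\Lambda}p(\xi_z)-1\Big|\\
&\le C\e^{-T}+\big((1+\delta^2)^{|\Lambda|}-1\big)^{1/2}\le CT^{-d/4},
\end{align*}
where we used $|\Lambda|\delta^2\le CT^{-d/2}$. This proves the first estimate.

Call $z$ raised if $\xi_z'\ge\xi_z+\gamma$. The sites are raised independently,
each with probability at least $\gamma\delta$. Let $\rho$ be the smallest value
of $|z|$ over the raised sites. Then $\Pb(\rho>R)\le\exp(-c\delta R^d)$ for
$R\ge1$, and so $\E\rho^2\le C\delta^{-2/d}=CT^{3/2}$. By Lemma
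\ref{lem_stab}-(ii), $w>0$ for $t>0$, and for $x\in Y$,
\[
w(s,x)\ge c\,\e^{-\kappa s}s^{-d/2}\exp\Big(-\frac{(\rho+C)^2}{4s}\Big).
\]
Hence $\av{\log(3/w(s))}\le C(s+T^{3/2}/s)\le CT^{3/4}$.
\end{proof}

We can now prove the first main result.

\begin{theorem}[Coarsening]\label{thm_coarsen}
Suppose that Assumptions \ref{assump_F} and \ref{assump_data} hold, and let
$d\ge1$. Then
\[
\hE(T)\le\frac{C}{\log T},\qquad T\ge2,
\]
where $C$ depends only on $d$, $F$, $\phi$, and $\gamma$.
\end{theorem}

\begin{proof}
Since $\hE\le C$ on $[1,\infty)$, we may assume that $T$ is large. Take $s$ and
$v$ from Lemma \ref{lem_sprinkle}, and note that $s\le T/2$. We have
$\alpha|\zeta|=-\alpha\zeta+2\alpha\zeta^+$. Lemmas \ref{lem_growth},
\ref{lem_modica}, and \ref{lem_sprinkle}, together with \eqref{dissip}, give
\[
\int_s^TD(t)\,\d t\le C\int_s^T\Av{\alpha|\zeta|+|u_t|}\,\d t\le CT^{3/4}.
\]
Hence $D(t)\le CT^{-1/4}$ for some $t\in[T/2,T]$. We apply Lemma
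\ref{lem_energy} at this time with $L=(\log T)/(8C_0)$. As $\hE$ is
nonincreasing,
\[
\hE(T)\le\hE(t)\le\frac{C}{\log T}+CT^{-1/8},
\]
which proves the theorem.
\end{proof}

For a symmetric quench we obtain the following description of the solution
near a fixed point.

\begin{corollary}\label{cor_sym}
Suppose in addition that $\xi_z$ and $-\xi_z$ have the same law. Then

{\rm(i)} for all $R>0$ and $\varepsilon\in(0,1)$, each of the two events
$\{\sup_{|x|\le R}|u(t,x)\mp1|<\varepsilon\}$ has probability tending to
$\frac12$ as $t\to\infty$;

{\rm(ii)} almost surely, $u(t,\cdot)$ converges locally uniformly to $1$ along
one sequence of times tending to infinity, and to $-1$ along another.
\end{corollary}

\begin{proof}
The functions $u(t,\cdot)$ with $t\ge1$ are uniformly bounded in $C^2$, and a
function with zero energy on a ball equals $1$ or $-1$ there. By compactness,
one of the two events in (i) occurs whenever $\int_{|x|\le R}\en(t)$ is small
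enough. Theorem \ref{thm_coarsen}, Markov's inequality, and the symmetry
$u\mapsto-u$ now give (i).

Let $A_k$ be the event that $\sup_{|x|\le k}|u(n,x)-1|<1/k$ for infinitely many
integers $n$. These events decrease with $k$, and $\Pb(A_k)\ge\frac12$ by (i)
and Fatou's lemma. Their intersection is invariant under translations, so it
has probability one by ergodicity. The same argument applies to $-1$. This
zero-one argument parallels the one used for spin systems in \cite{NaNeSt00}.
\end{proof}

\section{Selection of the majority phase}
\label{sect_select}

Let $G:\R\to[-1,1]$ be odd and nondecreasing, with $G(y_0)>0$ for some
$y_0\in(0,\frac12)$. Let the $\eta_z$ be independent and uniform on
$(-\frac12,\frac12)$. We consider the cell values
\begin{equation}\label{biased}
\xi_z=G(\eta_z+h),\qquad0\le h\le\tfrac14 .
\end{equation}
Every nonconstant symmetric law on $[-1,1]$ arises in this way with $h=0$, and
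$h$ measures the bias. If $G=a\sgn$ with $0<a\le1$, then $\xi_z=\pm a$ with
probabilities $\frac12\pm h$. If $G$ is linear on $[-\frac34,\frac34]$, then
$\xi_z$ is uniform on an interval whose midpoint is proportional to $h$.
Assumption \ref{assump_data}-(b) holds for all $h\in[0,\frac14]$ with the same
number $\gamma=\min\{G(y_0),\frac14(\frac12-y_0)\}$. Thus Theorem
\ref{thm_coarsen} holds uniformly in $h$.

Fix $t\ge2$ and define
\[
X=\int_Yu(t,x)\,\d x,\qquad m(h)=\E X .
\]
By Lemma \ref{lem_stab}, $|X|\le1$, and $X$ is nondecreasing and continuous in
each $\xi_z$. Hence $m$ is nondecreasing, and $m(0)=0$ by symmetry. Following
\cite{BKKKL92}, we expand $\eta_z=\sum_{k\ge1}2^{-k-1}\sigma_{z,k}$, where the
$\sigma_{z,k}$ are independent uniform signs. Then $X$ is nondecreasing in each
sign, so the numbers
\[
b_{z,k}=\E[X\sigma_{z,k}]
\]
are nonnegative. We write $b_*=\sup_{z,k}b_{z,k}$. The next lemma shows that,
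once the solution has coarsened, no single sign has much influence.

\begin{lemma}\label{lem_influence}
It holds that $b_*\le2\hE(t)^{1/4}$.
\end{lemma}

\begin{proof}
Let $\iota=(1,0,\dots,0)$ and $X'=\int_{Y+\iota}u(t,x)\,\d x$. By stationarity,
$\E[X'\sigma_{z,k}]=b_{z-\iota,k}$ and
$\E|X-X'|^2\le\av{|\nabla u|^2}\le2\hE(t)$. The signs are orthonormal, so
Bessel's inequality gives
\[
\sum_{z,k}b_{z,k}^2\le1,\qquad
\sum_{z,k}(b_{z,k}-b_{z-\iota,k})^2\le2\hE(t).
\]
By telescoping and the Cauchy--Schwarz inequality,
\[
b_{z,k}^2=\sum_{j\ge0}\big(b_{z-j\iota,k}^2-b_{z-(j+1)\iota,k}^2\big)
\le2\sqrt{2\hE(t)} ,
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{lem_russo}
At every $h\in(0,\frac14)$ where $m$ is differentiable, it holds that
$m'(h)\ge\sum_{z,k}b_{z,k}$.
\end{lemma}

\begin{proof}
Let $\xi^\pm$ be the right limits of $G$ at $h\pm\frac12$, so that
$\xi^-\le\xi_z\le\xi^+$. Put
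\[
J_z=\E\big[X|_{\xi_z=\xi^+}-X|_{\xi_z=\xi^-}\big].
\]
If all other cells are fixed, then $X=g(\eta_z+\frac12)$ with $g$ nondecreasing
on $(0,1)$. The conditional expectation of $X\sigma_{z,k}$ is the integral of
$g(y+2^{-k})-g(y)$ over those $y$ whose $k$th binary digit is zero. It is
therefore at most
\[
\int_0^{1-2^{-k}}\big(g(y+2^{-k})-g(y)\big)\,\d y\le2^{-k}(\sup g-\inf g).
\]
Averaging and summing over $k$, we get $\sum_kb_{z,k}\le J_z$.

For small $\varepsilon>0$, replace $\eta_z$ by $\eta_z+1$ at all sites where
$\eta_z<-\frac12+\varepsilon$. This only raises the cell values, and it
produces the law \eqref{biased} with bias $h+\varepsilon$. Fix a finite set
$\Lambda\subset\Z^d$. By monotonicity, we obtain a lower bound for
$m(h+\varepsilon)-m(h)$ by ignoring the replacements outside $\Lambda$ and
keeping only the events on which exactly one site $z\in\Lambda$ is replaced.
Each such event has probability $\varepsilon(1-\varepsilon)^{|\Lambda|-1}$. The
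conditional mean increment of $X$ on it tends to $J_z$ as $\varepsilon\to0$, by
the continuity of $X$ in $\xi_z$. Hence $m'(h)\ge\sum_{z\in\Lambda}J_z$, and we
let $\Lambda$ increase to $\Z^d$.
\end{proof}

We also need Talagrand's inequality \cite[Theorem 1.5]{Talagrand94}. It states
that there is an absolute constant $K$ such that every function
$g:\{-1,1\}^n\to\R$ satisfies, under the uniform measure,
\begin{equation}\label{talagrand}
\Var g\le K\sum_{i=1}^n
\frac{\|\Delta_ig\|_2^2}{\log\big(\e\|\Delta_ig\|_2/\|\Delta_ig\|_1\big)} .
\end{equation}
Here $\Delta_ig$ is $g$ minus its average over the $i$th variable, and terms
with $\Delta_ig=0$ are omitted.

\begin{theorem}[Phase selection]\label{thm_select}
Suppose that Assumptions \ref{assump_F} and \ref{assump_data}-{\rm(a)} hold,
let $d\ge1$, and let the cell values be given by \eqref{biased} with
$0<h\le\frac14$. Then
\[
\Av{|u(t)-1|}\le C(\log t)^{-c_0h},\qquad t\ge2,
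\]
where $c_0>0$ is an absolute constant and $C$ depends only on $d$, $F$, $\phi$,
and $G$. In particular, $\sup_{|x|\le R}|u(t,x)-1|\to0$ in probability for
every $R>0$.
\end{theorem}

\begin{proof}
Let $g$ be the conditional expectation of $X$ given finitely many signs, and
let $i=(z,k)$ be one of them. Since $g$ is nondecreasing and $|g|\le1$, we have
$\|\Delta_ig\|_1=b_i$ and $\|\Delta_ig\|_2^2\le b_i$. The function
$y\mapsto y^2/\log(\e y/b_i)$ is increasing for $y\ge b_i$. The $i$th term in
\eqref{talagrand} is therefore at most $2b_i/\log(\e^2/b_*)$. Letting the set
of signs increase and using Lemma \ref{lem_russo}, we obtain, for almost every
value of the bias,
\begin{equation}\label{diffineq}
m'\ge\frac1{2K}\log\frac{\e^2}{b_*}\,\Var X .
\end{equation}

We may assume that $t$ is large. By Theorem \ref{thm_coarsen} and Lemma
\ref{lem_influence}, $\log(\e^2/b_*)\ge\frac18\log\log t$ for all values of the
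bias in $[0,\frac14]$. By Poincar\'e's inequality on $Y$ and the bound
$1-u^2\le C\psi$,
\[
\E X^2\ge\av{u^2}-C\av{|\nabla u|^2}\ge1-C\sqrt{\hE(t)}\ge1-C_1(\log t)^{-1/2}.
\]
As $0\le m\le1$, it follows that $\Var X\ge M$, where
$M=1-m-C_1(\log t)^{-1/2}$.

Set $c_0=\min\{1,1/(16K)\}$ and $\lambda=c_0\log\log t$. The function $M$ is
nonincreasing, $M(0)\le1$, and \eqref{diffineq} gives $M'\le-\lambda M$ almost
everywhere. The singular part of the derivative of $M$ is nonpositive, so
$\e^{\lambda h}M(h)$ is nonincreasing. Consequently,
\[
\Av{|u(t)-1|}=1-m(h)\le(\log t)^{-c_0h}+C_1(\log t)^{-1/2},
\]
which gives the estimate because $c_0h\le\frac14$. The last assertion follows
from stationarity and the uniform bound on $\nabla u$.
\end{proof}

\begin{remark}\rm
By Lemma \ref{lem_stab}-(ii), the conclusion extends to independent cell values
whose common law stochastically dominates \eqref{biased} for some $h>0$. For
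the random checkerboard with $\Pb(\xi_z=1)=p=1-\Pb(\xi_z=-1)$, we thus have a
complete trichotomy. The solution tends in probability to $1$ if $p>\frac12$
and to $-1$ if $p<\frac12$, while for $p=\frac12$ it behaves as in Corollary
\ref{cor_sym}.
\end{remark}

\section{Optimality of the rate in one dimension}
\label{sect_sharp}

In this section $d=1$. We need a form of the exponentially slow motion of
transition layers \cite{CaPe89,Chen04,FuHa89} that assumes nothing about the
solution outside an interval, and we include its short proof.

\begin{lemma}\label{lem_slow}
There are constants $c_1,c_2,R_0>0$ with the following property. If $R\ge R_0$
and $u(t,\cdot)\ge\frac12$ on $[-R,R]$, then $u(t+s,0)>0$ whenever
$c_1R\le s\le\e^{c_2R}$.
\end{lemma}

\begin{proof}
We may take $t=0$. By Lemma \ref{lem_psi}, the spatially constant solution with
initial value $\frac12$ is at least $1-\e^{-cs}$ at time $s$. Compare it, by
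\eqref{local}, with the solution whose initial value is
$\min\{u(0),\frac12\}$; the latter lies below $u$. If $c_1$ is small enough, we
obtain $u(c_1R,x)\ge1-C\e^{-cR}$ for $|x|\le R/2$. Thus, for every
sufficiently small $c_2$ and all large $R$,
\begin{equation}\label{plateau}
u(c_1R,x)\ge1-\varepsilon\quad\text{for }|x|\le R/2,\qquad
\varepsilon=\e^{-c_2R}.
\end{equation}

Let $\vartheta:[-1,1]\to[-1,1]$ be smooth, equal to $1$ on $[-1,0]$ and to $-1$
on $[\frac12,1]$. Define $P\ge0$ on $[-1,1-\varepsilon]$ by
\[
P(y)^2=2F(y)+2F(1-\varepsilon)\vartheta(y).
\]
For small $\varepsilon$, Lemma \ref{lem_psi} gives
$P^2\ge c((1+y)^2+\varepsilon^2)$ on $[-1,\frac12]$ and
$P^2\ge c((1-y)^2-\varepsilon^2)$ on $[\frac12,1-\varepsilon]$. Hence
\[
l=\int_{-1}^{1-\varepsilon}\frac{\d y}{P(y)}\le C\log\frac1\varepsilon\le\frac R4,
\]
provided that $c_2$ is small. Let $U$ equal $1-\varepsilon$ on $(-\infty,0]$,
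decrease strictly according to $U'=-P(U)$ on $[0,l]$, and equal $-1$ on
$[l,\infty)$. On $(0,l)$ we have
\[
U''+f(U)=F(1-\varepsilon)\vartheta'(U)\ge-\nu P(U)=\nu U',
\qquad\nu=C\varepsilon^2,
\]
because $P\ge c$ on the support of $\vartheta'$. Moreover,
$f(1-\varepsilon)\ge0$, the function $U$ is $C^1$ at $0$, and its corner at $l$
is convex. Therefore $U(|x|-R/4+\nu s)$ is a weak subsolution of \eqref{model}
as long as $\nu s<R/4$. By \eqref{plateau}, it lies below $u(c_1R+s,x)$ at
$s=0$. The comparison principle gives $u(c_1R+s,0)\ge1-\varepsilon$ for
$0\le s\le1/\varepsilon$ when $R$ is large.
\end{proof}

\begin{theorem}[Optimality in one dimension]\label{thm_sharp}
Suppose that Assumptions \ref{assump_F} and \ref{assump_data} hold, that $d=1$,
and that $\xi_z$ and $-\xi_z$ have the same law. Then, with $t_k=\exp(2^k)$,
\[
\sum_{k\ge1}\hE(t_k)\log t_k=\infty .
\]
In particular, $\limsup_{t\to\infty}\hE(t)\,\log t\,(\log\log t)^a=\infty$ for
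every $a>1$.
\end{theorem}

\begin{proof}
Let $t\ge1$ and $R\ge1$. If $|u(t,x)|\le\frac12$ at some $x\in[-R,R]$, the
bound on $u_x$ gives $\int_{-R}^R\en(t)\ge c$. Hence, outside an event of
probability at most $CR\hE(t)$, we have either $u(t)>\frac12$ on all of
$[-R,R]$ or $u(t)<-\frac12$ on all of $[-R,R]$.

Put $\tau_k=\sgn u(t_k,0)$. We apply Lemma \ref{lem_slow} to $\pm u$ with
$t=t_k$, $s=t_{k+1}-t_k$, and $R=2^{k+1}/c_2$. For large $k$ it gives
\[
\Pb(\tau_{k+1}\ne\tau_k)\le C2^k\hE(t_k).
\]
Suppose that the series converges. By the Borel--Cantelli lemma, $\tau_k$
converges almost surely to a limit $\tau$. The first paragraph with $R=1$ shows
that, with probability tending to one, $u(t_k,0)$ and $u(t_k,1)$ are nonzero
and have the same sign. Thus $\tau\in\{-1,1\}$, and $\tau$ is invariant under
translations. By ergodicity it is almost surely constant, which contradicts the
symmetry of its law. The last assertion follows because
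$\sum_kk^{-a}<\infty$.
\end{proof}

\section{Concluding remarks}
\label{sect_conclusion}

We have proved that the Allen--Cahn equation, and the other equations covered
by Assumption \ref{assump_F}, coarsen from independent data in every dimension,
and that every bias of the form \eqref{biased} selects a phase. The stabilized
form \eqref{duhamel} enters both proofs. Its lower bound makes a sparse
perturbation felt everywhere, its upper bound limits the number of cells that
matter up to a given time, and its monotonicity allows the use of influence
inequalities.

Several questions remain open. For $d\ge2$ we do not obtain the rate $t^{-1/2}$,
or any power of $t$. The logarithm arises in Lemma \ref{lem_energy} and
reflects flat parallel layers, whose instability is exponentially weak in their
spacing. A better rate would require showing that such layers are rare.
Theorem \ref{thm_select} gives convergence in mean and in probability, and we
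have not proved almost sure convergence. Finally, the proof of Theorem
\ref{thm_coarsen} uses the fact that $\nabla u$ solves the linearized equation.
It therefore does not apply to spatial discretizations, in which interfaces can
be pinned, nor to the stochastic Ising model.

\end{document}
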